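\documentclass[aps,10pt,prd,a4paper,onecolumn,notitlepage,nofootinbib]{revtex4-1}
\usepackage{amsmath,amssymb}
\allowdisplaybreaks
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\pa}{\partial}
\newcommand{\ep}{\epsilon}
\newcommand{\tr}{\mathrm{tr}\,}
\newcommand{\xin}{x_{\rm in}}
\newcommand{\rin}{r_{\rm in}}

\begin{document}

\title{General-relativistic rotation laws in fluid tori:\\ exact solutions with convergent post-Newtonian series}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The rotation laws of Mach and Malec reproduce the first post-Newtonian equations of self-gravitating tori, provided that an exact solution analytic in $1/c$ exists. We prove that such solutions exist. Every nondegenerate Newtonian polytropic torus, single or surrounding a point mass, is the limit of a family of exact, asymptotically flat solutions of the Einstein--Euler equations. The point mass becomes a regular black hole, whose limiting spin can have any subextremal value. The post-Newtonian series of these spacetimes converge. We construct nondegenerate tori for all monomial rotation curves, including the Keplerian one.
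\end{abstract}

\maketitle

\section{Introduction}

A stationary barotropic torus is specified by an equation of state and a rotation law $j(\Omega)$. Mach and Malec \cite{MM} found general-relativistic laws whose Newtonian limits are the monomial curves $\Omega_0=w/r^{2/(1-\delta)}$. Their main result is conditional: if there is an exact solution analytic in $c^{-2}$, then it obeys the Newtonian (0PN) and first post-Newtonian (1PN) equations. The laws were later extended to constant linear velocity \cite{KMM} and to spinning black holes \cite{Karkowski,KM}, with the analysis still formal and limited to the 1PN order. Self-gravitating fluid tori around black holes have been computed numerically \cite{NE,AP,Shibata,Karkowski}, but we know of no proof that they exist. The closest theorems concern other systems. Heilig \cite{Heilig} constructed rigidly rotating stars that depend analytically on $1/c$ (see \cite{OS}, and also \cite{Makino1}). Jabiri \cite{Jabiri} constructed light shells of collisionless matter around Kerr black holes.

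In this paper we prove the existence assumed in \cite{MM}. We obtain exact solutions for a general differential rotation law, with or without a spinning black hole, and show that their post-Newtonian series converge. The torus need not be light compared with the hole.

Like Heilig, we apply the implicit function theorem at $c=\infty$. The new difficulty is that the horizon shrinks to a point there, so the limit is singular. We remove this singularity with the soliton transformation of Belinskii and Zakharov \cite{BZ}. It is known that such transformations relate distorted black holes to regular vacuum fields \cite{Tomimatsu,AH}. We show that the relation is analytic in $1/c$ and loses no derivatives, which allows us to couple it to the fluid.

\section{Hydrodynamical equations}

We put $G=1$, $\ep=1/c$, $x^0=ct$ and $R=\sqrt{r^2+z^2}$. The fluid has $T^{\mu\nu}=\rho(c^2+h)u^\mu u^\nu+pg^{\mu\nu}$, with $u\propto\pa_0+\ep\Omega\pa_\phi$. It is a polytrope, $p=K\rho^{1+1/n}$, of any index $n>1$. Thus $\rho(h)=[h_+/((n+1)K)]^n$, where $h_+=\max(h,0)$. The metric is
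\be\label{metric}
ds^2=-e^{2F}(dx^0+\mathcal A\,d\phi)^2+W^2e^{-2F}d\phi^2+e^{2\ep^2\alpha}(dr^2+dz^2),
\ee
where
\[
F=\ep^2U,\qquad \mathcal A=\ep^3A,\qquad W=rB,\qquad B=1+\ep^4b,\qquad \alpha=-U+\ep^2q .
\]
The potentials $\nu,\beta,\omega$ of \cite{KEH,MM} follow from $r^2e^{2\ep^2\beta}=g_{\phi\phi}$, $re^{\ep^2(\beta+\nu)}=W$ and $g_{\phi\phi}\omega=e^{2F}A$.

Let $\mathbf A=A\nabla\phi$ and $v=\Omega We^{-2F}/(1+\ep^4\Omega A)$. The Einstein equations in the $(x^0,\phi)$ block are equivalent to (see, e.g., \cite{Makino2})
\begin{subequations}\label{field}
\begin{align}
\Delta U+\nabla\ln B\cdot\nabla U+\frac{\ep^4e^{4F}}{2B^2}|\nabla\times\mathbf A|^2
&=4\pi e^{2\ep^2\alpha}\left[\rho(1+\ep^2h)\frac{1+\ep^2v^2}{1-\ep^2v^2}+2\ep^2p\right],\label{fU}\\
\Delta\mathbf A-\nabla(4F-\ln B)\times(\nabla\times\mathbf A)
&=-16\pi e^{2\ep^2\alpha-2F}\rho(1+\ep^2h)\frac{Wv}{1-\ep^2v^2}\nabla\phi,\label{fA}\\
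\left(\pa_r^2+2r^{-1}\pa_r+\pa_z^2\right)b&=16\pi e^{2\ep^2\alpha}pB.\label{fb}
\end{align}
\end{subequations}
The first two equations are written in flat $\mathbb R^3$. The operator in the third is the Laplacian of $\mathbb R^4$. Let $\pa$ be the derivative with respect to $\zeta=z+ir$. The trace-free part of the $(r,z)$ block reads $dq=\vartheta$, where $\vartheta$ is the real one-form with
\be\label{theta}
\vartheta_\zeta=\frac{1}{2\pa W}\left[\pa^2(rb)+2W(\pa U)^2-\frac{\ep^2e^{4F}}{2W}(\pa A)^2\right].
\ee
If all these equations and the Euler equations hold, and the metric is $C^3$, the Bianchi identity says that the residual of the remaining trace equation, multiplied by $dW$, is zero. That equation is therefore automatic when $dW\ne0$.

Define $N$ by $e^{2\ep^2N}=e^{2F}(1+\ep^4\Omega A)^2(1-\ep^2v^2)$. It is analytic at $\ep=0$, where it equals $U-r^2\Omega^2/2$. The angular momentum per unit mass used in \cite{MM} is $-\pa N/\pa\Omega$. The Euler equations follow from the rotation law and the Bernoulli equation,
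\be\label{Bernoulli}
-\frac{\pa N}{\pa\Omega}=j(\Omega),\qquad \ep^{-2}\ln(1+\ep^2h)+N+\int j\,d\Omega=C .
\ee
For rigid rotation the first equation is replaced by $\Omega=w$ and the integral is omitted. Baryon conservation holds by symmetry.

\textit{A comment on the integrability of $dq=\vartheta$.} Suppose that (\ref{field}) and (\ref{Bernoulli}) hold with some $q\in C^1$, and that $U,A,b\in C^3$. Then
\be\label{consistency}
\mathrm{Im}\,\bar\pa\vartheta_\zeta=\pa\bar\pa W\;\mathrm{Im}\,\frac{\pa q-\vartheta_\zeta}{\pa W}.
\ee
The left side is a constant multiple of $d\vartheta$. Makino \cite{Makino2} obtained this relation for constant $\Omega$; we need it in general.

Set $c=1$ for the moment. Let $g$ be the $(x^0,\phi)$ block of the metric, $J=g^{-1}\pa g$, and $\mathsf R^a{}_b=8\pi[\rho(1+h)u^au_b+(\rho(1+h)/2-p)\delta^a_b]$. Equations (\ref{field}) read $\bar\pa(WJ)+\pa(W\bar J)=-We^{2\alpha}\mathsf R$. The equation $dq=\vartheta$ reads $\pa\alpha=\Theta$, where
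\be\label{Theta}
2\Theta\,\pa W=W\pa^2\ln W+\tfrac14W\tr J^2 .
\ee
Since $\bar\pa J-\pa\bar J=[J,\bar J]$, we have
\[
\bar\pa(W\tr J^2)=-\pa W\,\tr J\bar J-We^{2\alpha}\tr J\mathsf R .
\]
Apply $\bar\pa$ to (\ref{Theta}) and insert $\pa\bar\pa W=4\pi pWe^{2\alpha}$. The terms with $\pa p$ and $u^au^b\pa g_{ab}$ cancel by the Euler equation $\pa p=\frac12\rho(1+h)u^au^b\pa g_{ab}$. What remains is $\bar\pa\Theta=(\pa\alpha-\Theta)\,\pa\bar\pa W/\pa W$ plus real terms. This gives (\ref{consistency}).

\section{Rotation laws}

Let $\Omega_0(r)>0$ be an analytic Newtonian rotation curve. We call a law $j(\Omega,\ep)$ \emph{admissible} if it is analytic in both arguments near $(\Omega_0(r),0)$ and
\be
j(\Omega_0,0)=r^2\Omega_0,\qquad \pa_\Omega j(\Omega_0,0)\neq r^2
\ee
for the radii considered. We also admit rigid rotation. The law of \cite{MM},
\be\label{law}
j=\frac{w^{1-\delta}\Omega^\delta}{1-\ep^2\kappa w^{1-\delta}\Omega^{1+\delta}+\ep^2\Psi},
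\ee
is admissible for $w>0$, $\delta\le0$ and any constants $\kappa,\Psi$, because $\pa_\Omega j(\Omega_0,0)=\delta r^2$. So is the law of \cite{KM}, with its spin parameter proportional to $\ep^2$. Negative $w$ corresponds to $\phi\to-\phi$.

Let $M\ge0$ be the central mass and $\Phi=-M/R-\int r\Omega_0^2\,dr$. For an admissible law, Eqs.~(\ref{Bernoulli}) determine $\Omega$ and $h$ near $\ep=0$ as analytic functions,
\be\label{hfun}
h=\mathfrak h(r,U,A,b,C,\ep),\qquad \mathfrak h|_{\ep=0}=C-U+\int r\Omega_0^2\,dr .
\ee

All configurations below are even in $z$. Let $\mathcal N$ be a bounded smooth domain whose closure lies in the half-plane $r>0$. Denote by $U[\rho]$ the Newtonian potential of an axisymmetric density supported in $\mathcal N$. A \emph{Newtonian torus} is a continuous solution on $\overline{\mathcal N}$ of
\be\label{newton}
h_0=c_0-\Phi-U[\rho(h_0)],
\ee
such that $h_0<0$ on $\pa\mathcal N$ and $\nabla h_0\ne0$ on the surface $\mathcal S=\{h_0=0\}$. We mark its inner edge $\xin=(\rin,0)\in\mathcal S$. The torus is \emph{nondegenerate} if
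\be\label{nondeg}
\eta=\mathrm{const}-U[\rho'(h_0)\eta],\qquad \eta(\xin)=0,
\ee
has no nonzero continuous solution even in $z$.

We shall prove two statements.

\medskip
{\bf Theorem 1. Take a nondegenerate Newtonian torus, an admissible rotation law and $\chi\in(-1,1)$. For every sufficiently large $c$ there is an exact stationary, axisymmetric and asymptotically flat solution of the Einstein--Euler equations with the following properties.}

(i) The fluid has the given $K$ and $n$, obeys the rotation law exactly, and has its inner edge at $\xin$. The metric is at least $C^3$ and the axis is regular. The Newtonian limit is the given torus.

(ii) If $M>0$, the spacetime has a regular bifurcate Killing horizon with spherical sections. Near the horizon, in units of $M/c^2$, the metric tends as $c\to\infty$ to the Kerr metric with dimensionless spin $\chi$. If $M=0$, the solution is regular everywhere.

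(iii) Given a neighbourhood of $\mathcal S$, there are diffeomorphisms $\Xi_c$, equal to the identity outside it, such that $U,A,b,q,h,\Omega$ composed with $\Xi_c$ are sums of power series in $1/c$. On each compact subset of their domains that avoids the origin, the series converge uniformly for large $c$. The spacetimes do not depend on the neighbourhood. In particular, the series in the original coordinates converge at every point other than the origin and the points of $\mathcal S$.

(iv) If the law is even in $\ep$, and $\chi=0$ or $M=0$, only powers of $c^{-2}$ occur.

\medskip
{\bf Theorem 2. Let $\rin^3\Omega_0^2(\rin)>M\geq 0$ and $n>1$. For every sufficiently small $\ell$ there are $K>0$ and a nondegenerate Newtonian torus with equatorial edges $\rin$ and $\rin+2\ell$.}

\medskip
For a monomial curve with $\delta\ne-1/3$ such radii $\rin$ always exist. For the Keplerian curve, $\delta=-1/3$, the condition is $w^2>M$.

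Thick nondegenerate tori exist as well. Suppose that $\Phi(\xin)-\Phi$ describes a test torus, with the sign and gradient properties required of $h_0$. Such tori surround the local minimum that $\Phi$ has when $M>0$ and $-1/3<\delta\le0$. Treat $K^{-n}$ as a small parameter in (\ref{newton}) and impose $h_0(\xin)=0$. At $K^{-n}=0$ the linearization is $(\eta,\dot c_0)\mapsto(\eta-\dot c_0,\eta(\xin))$, which is invertible. The implicit function theorem gives a nondegenerate torus for every large $K$.

\section{Newtonian tori}

We prove Theorem 2 by making rigorous the leading order of the thin-ring expansion \cite{Ostriker}. Write $U[\rho](x)=-\int\mathcal K(x,x')\rho(x')\,dr'dz'$. The kernel is $4r'/\sqrt{(r+r')^2+(z-z')^2}$ times a complete elliptic integral of the first kind. Expanding that integral at unit modulus gives
\[
\mathcal K=-2\mathcal K_1\ln|x-x'|+\mathcal K_2,\qquad \mathcal K_1=1+\frac{r'-r}{2r}+\mathcal O(|x-x'|^2),
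\]
with $\mathcal K_1,\mathcal K_2$ analytic near the diagonal.

Put $x=(\rin+\ell+\ell\xi_1,\ell\xi_2)$, $\mathcal N=\{|\xi|<2\}$, $L=\ln(1/\ell)$ and $h_0=u/(\Lambda L)$. The number $\Lambda>0$ ranges over a compact interval. Choose $K$ so that $4\pi\ell^2\rho=u_+^n/(\Lambda L)$. Then (\ref{newton}) becomes the case $c_2=0$ of
\be\label{ring}
u=c_1+c_2\xi_1+\mathcal Gu_+^n-\ell L\left[\Lambda\,\pa_r\Phi(\xin)+\frac{\mathfrak m}{4\pi\rin}\right]\xi_1+\ell\,\mathcal R(u).
\ee
Here $c_1$ is a constant, $\mathfrak m=\int u_+^n\,d^2\xi$, and $\mathcal G$ is convolution with $-(2\pi)^{-1}\ln|\xi|$. The remainder $\mathcal R$ and its derivative in $u$ are bounded in $C^1$, uniformly in $\ell$, on bounded sets. We impose $u(\pm1,0)=0$.

\textit{The limit $\ell=0$.} There is a radial solution $u_*$ of $\Delta u_*+(u_*)_+^n=0$ in the plane with $u_*(1)=0$ and $u_*'<0$ away from the centre. Consider solutions of
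\be\label{limitlin}
\eta=\mathrm{const}+\mathcal G\big(n(u_*)_+^{n-1}\eta\big)
\ee
that are even in $\xi_2$. They are combinations of
\[
\eta_T=\pa_1u_*,\qquad \eta_S=\xi\cdot\nabla u_*+\frac{2u_*}{n-1}
\]
(compare \cite{DY}). Indeed, the Fourier modes 0 and 1 each have a one-dimensional space of regular solutions. For a mode $k\ge2$, the ratio $f=\eta_k/u_*'$ tends to zero at $t=|\xi|=0$ and at infinity. It satisfies $(tu_*'^2f')'=(k^2-1)u_*'^2f/t$, so it vanishes by the maximum principle. Note that
\be\label{modes}
\eta_T(\pm1,0)=\pm u_*'(1),\quad \eta_S(\pm1,0)=u_*'(1),\quad
\int n(u_*)_+^{n-1}\eta_T=0,\quad \int n(u_*)_+^{n-1}\eta_S=\frac{2\mathfrak m_*}{n-1}.
\ee

For any $u$ negative on $\pa\mathcal N$ and any $\eta$, with $\varrho=nu_+^{n-1}\eta$, we have
\be\label{force}
\int u_+^n\,\pa_1u=0,\qquad \int\left(\varrho\,\pa_1u+u_+^n\,\pa_1\eta\right)=0 .
\ee
When the integral equations are inserted into these identities, the terms with $\mathcal G$ cancel, because $\pa_1\mathcal G$ is antisymmetric.

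\textit{Existence.} At $\ell=0$ the linearization of (\ref{ring}) and of the two constraints, with respect to $(u,c_1,c_2)$, is Fredholm of index zero on $C^1\times\mathbb R^2$. For an element of its kernel, the second identity (\ref{force}) shows that the variation of $c_2$ is zero. Then (\ref{modes}) shows that $\eta=0$. Hence for small $\ell$ there is a solution, continuous in $\Lambda$, with $u\to u_*$ in $C^1$. The first identity (\ref{force}) gives
\be\label{balance}
\frac{c_2}{\ell L}=\Lambda\,\pa_r\Phi(\xin)+\frac{\mathfrak m}{4\pi\rin}+\mathcal O(L^{-1}).
\ee
By hypothesis $\pa_r\Phi(\xin)<0$. So $c_2$ changes sign near $\Lambda=-\mathfrak m_*/(4\pi\rin\pa_r\Phi(\xin))$, and it vanishes for some $\Lambda$. This yields the torus.

\textit{Nondegeneracy.} Suppose that (\ref{nondeg}) has solutions with $\sup|\eta|=1$ along a sequence $\ell\to0$. They satisfy, in $C^1$,
\[
\eta=\mathrm{const}+\mathcal G\varrho-\frac{\ell L}{4\pi\rin}\,\xi_1\int\varrho+\mathcal O(\ell).
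\]
By (\ref{balance}) the bracket in (\ref{ring}) is $\mathcal O(L^{-1})$. The second identity (\ref{force}) therefore gives $\ell L\,\mathfrak m\int\varrho=\mathcal O(\ell)$, so $\int\varrho\to0$. A subsequence converges uniformly to a nonzero solution of (\ref{limitlin}) with $\int\varrho=0$ and $\eta(-1,0)=0$. This contradicts (\ref{modes}), and Theorem 2 is proved.

\section{The central black hole}\label{hole}

Fix $0<s<\min(1,n-1)$. From now on $u=(U,\mathbf A,b)$ denotes a triple of potentials with the symmetries above, the first two on $\mathbb R^3$ and the third on $\mathbb R^4$. Let $\mathsf X$ and $\mathsf Y$ be the weighted H\"older spaces of such triples, of class $C^{2,s}$ with falloff $R^{-3/4}$ and of class $C^s$ with falloff $R^{-11/4}$. By the Newtonian potential formula and Schauder estimates \cite{GT}, the Laplacian maps $\mathsf X$ isomorphically onto $\mathsf Y$.

Choose a disc $\mathcal D\supset\overline{\mathcal N}$, symmetric in $z$, with closure in $r>0$. Choose $R_0$ so that $\overline{\mathcal D}$ lies outside $R\le2R_0$. Let $\mathsf X_0\subset\mathsf X$ consist of the triples harmonic in the ball $R\le R_0$, and $\mathsf Y_0\subset\mathsf Y$ of those vanishing there. A map between Banach spaces is called analytic if it is locally a norm-convergent power series. Put $u_M=(-M/R,0,0)$.

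{\bf We shall show that each $u\in\mathsf X_0$ determines, for small $\ep\neq0$, a vacuum black hole in the ball. Its potentials $u^\sharp$ on the shell $R_0/2\le R\le R_0$ are analytic in $(u,\ep)$ with values in $C^{2,s}$, also at $\ep=0$, where $u^\sharp=u+u_M$.}

\textit{The seed.} Keep $b$, and solve the vacuum equations (\ref{fU}) and (\ref{fA}) in the ball with the boundary values of $u$. The nonlinear terms carry a factor $\ep^2$. The implicit function theorem gives a solution $u+\mathcal O(\ep^2)$, analytic in $(u,\ep)$. If $M=0$ this is already $u^\sharp$. Assume $M>0$. In the rest of this section $F$ and $\mathcal A$ refer to this regular seed.

The function $W$ is harmonic in $(r,z)$. Let $Z=z+\mathcal O(\ep^4)$ be its conjugate, vanishing at the origin. We have $*dZ=dW$ and $*dW=-dZ$, where $*dz=dr$ and $*dr=-dz$. Both $Z$ and $W^2$ belong to $C^{2,s}$ and depend analytically on $(u,\ep)$.

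Elliptic analyticity estimates \cite{Morrey} are uniform for $(u,\ep)$ in a small complex neighbourhood. They extend the seed holomorphically, with uniform bounds, to a fixed complex neighbourhood of the origin. By axial symmetry, $F$ and $\mathcal A/W^2$ are there holomorphic functions of $(W^2,Z)$ and of the parameters $(u,\ep)$.

\textit{The transformation.} Set $\sigma_1=-\sigma_2=\sigma=\ep^2M\sqrt{1-\chi^2}$. Define, for $i=1,2$,
\[
Z-\sigma_i=d_i\cos\theta_i,\quad W=d_i\sin\theta_i,\quad \mu_i=W\tan(\theta_i/2),\quad P_i=\cos\theta_i+\sin\theta_i\,* .
\]
We use the following result \cite{BZ,BV}. Let $g$ be the $(x^0,\phi)$ block of a vacuum metric, with $\det g=-W^2$. The linear systems
\be\label{lax}
d\mathsf m_i=-\tfrac12(1+P_i)(g^{-1}dg)\,\mathsf m_i
\ee
for two-component vectors are integrable; they are the Lax pair evaluated at the poles $\mu_i$. Wherever $\det\Gamma\ne0$,
\be\label{dress}
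g^\sharp=-\frac{\mu_1\mu_2}{W^2}\Big[g-\sum_{i,j}(\Gamma^{-1})_{ij}\frac{g\mathsf m_i\otimes g\mathsf m_j}{\mu_i\mu_j}\Big],\qquad
\Gamma_{ij}=\frac{g(\mathsf m_i,\mathsf m_j)}{W^2+\mu_i\mu_j},
\ee
is again a vacuum solution with the same determinant. Its conformal factor in the $(r,z)$ plane is that of the seed times $\mathrm{const}\,(\mu_1\mu_2)^3\det\Gamma/[W^2(\mu_1-\mu_2)^2]$.

Introduce $e^0=e^F(dx^0+\mathcal A\,d\phi)$, $e^1=e^{-F}d\phi$ and the twist form
\[
\tau=e^{2F}W^{-1}*d\mathcal A=-\ep^3e^{2F}B^{-1}\,\nabla\times\mathbf A .
\]
Write $e^0(\mathsf m_i)=H_i\cos\psi_i$ and $We^1(\mathsf m_i)=H_i\sin\psi_i\cot(\theta_i/2)$. Then (\ref{lax}) becomes
\be\label{riccati}
d\psi_i=\tfrac12\tau+P_i\left(\sin2\psi_i\,dF-\tfrac12\cos2\psi_i\,\tau\right),\qquad
d\ln H_i=-P_i\left(\cos2\psi_i\,dF+\tfrac12\sin2\psi_i\,\tau\right).
\ee
At the origin we prescribe $H_i=1$, $\psi_1=\psi_*$ and $\psi_2=\pi/2-\psi_*$, where $\sin2\psi_*=\chi$ and $|\psi_*|<\pi/4$. The equations are compatible with reflection, and uniqueness gives $\psi_2(r,z)=\pi/2-\psi_1(r,-z)$.

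Let $X=\sigma x=(d_1+d_2)/2$ and $y=Z/X$. In this section $x\geq1$ and $|y|\le1$ are the spheroidal coordinates, so that $d_{1,2}=\sigma(x\mp y)$ and $W^2=(X^2-\sigma^2)(1-y^2)$. Define the functions
\be\label{mal}
m=\sigma\frac{\sin(\psi_1+\psi_2)}{\sin(\psi_2-\psi_1)},\quad
a=\sigma\cot(\psi_2-\psi_1),\quad
l=\sigma\frac{\cos(\psi_1+\psi_2)}{\sin(\psi_2-\psi_1)},\quad
\Sigma=(X+m)^2+(ay-l)^2 .
\ee
Here $m$ and $a$ are even in $z$, and $l$ is odd. The matrix $\tilde\Gamma_{ij}=\mu_i\mu_j\Gamma_{ij}/(H_iH_j)$ has
\[
\tilde\Gamma_{ii}=\frac{\cos\theta_i-\cos2\psi_i}{2},\quad
\tilde\Gamma_{12}=\frac{y\cos(\psi_2-\psi_1)-\cos(\psi_1+\psi_2)}{2},\quad
\det\tilde\Gamma=-\frac{(1-y^2)\Sigma\sin^2(\psi_2-\psi_1)}{4d_1d_2}.
\]
Substitution into (\ref{dress}) gives the new metric,
\begin{align}
ds^2&=-\frac{X^2-\sigma^2}{\Sigma}\,\varpi_1^2+\frac{1-y^2}{\Sigma}\,\varpi_2^2
+E\left(\frac{dx^2}{x^2-1}+\frac{dy^2}{1-y^2}\right),\label{KN}\\
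\varpi_1&=e^0+\left[a(1+y^2)-2ly\right]e^1,\qquad
\varpi_2=a\,e^0+\left[a^2-l^2-(X+m)^2\right]e^1 .\nonumber
\end{align}
The function $E$ is a constant multiple of $(H_1H_2)^2\Sigma\sin^2(\psi_2-\psi_1)$ times the conformal factor of the seed in the coordinates $(W,Z)$. The substitution is purely algebraic. It is the same calculation that produces the Kerr--NUT metric from a flat seed \cite{BZ}, except that $m,a,l$ are now functions.

\textit{Analyticity of the angles.} Near the origin use $(d_i,Z)$ as coordinates. Then $W^2=d_i^2-(Z-\sigma_i)^2$, and
\[
P_i\,dZ=d(d_i),\qquad P_i\,d(W^2)=2\left[(Z-\sigma_i)\,d(d_i)-d_i\,dZ\right].
\]
Both $dF$ and $\tau$ are holomorphic combinations of $d(W^2)$ and $dZ$. The coefficients of (\ref{riccati}) are therefore holomorphic in $(d_i,Z,u,\ep)$ on a fixed polydisc, and they are $\mathcal O(\ep^2)$. Integrability holds on a real open set, hence identically. The initial point $(d_i,Z)=(\sigma,0)$ is analytic in $\ep$. By the Frobenius theorem, $\psi_i$ and $H_i$ are holomorphic in $(d_i,Z,u,\ep)$. In particular they are analytic in $(x,y)$ up to $x=1$ and $y=\pm1$.

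On any region $R_1\le R\le R_0$ with $R_1>0$, the distances $d_i$ are analytic in $(u,\ep)$ with values in $C^{2,s}$, for small $\ep$. Integrating (\ref{riccati}) radially from a small sphere gives $\psi_i$ as an analytic map into $C^0$. The operation $r*$ is, up to sign, the vector product with $\pa_\phi$. So $P_i$ preserves the H\"older classes of axisymmetric meridional one-forms in $\mathbb R^3$. Repeated use of (\ref{riccati}) now shows that $\psi_i$ is analytic with values in $C^{2,s}$.

Throughout the ball, $\psi_i$ differs from its initial value by $\mathcal O(\ep^2)$. Thus $\Sigma>0$, and
\be\label{orders}
m=\ep^2M+\mathcal O(\ep^4),\qquad a=\ep^2\chi M+\mathcal O(\ep^4),\qquad l=\mathcal O(\ep^4).
\ee

\textit{The axis and the horizon directions.} Where $P_i=1$, Eq.~(\ref{riccati}) gives $d(e^{2F}\cot\psi_i)=-e^{2F}\tau$. Where $P_i=-1$, it gives $d(e^{2F}\tan\psi_i)=e^{2F}\tau$. On the upper axis $y=1$ we have $P_1=P_2=1$, so
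\be\label{k0}
k_0=2e^{-2F}(a-l)=\frac{4\sigma}{e^{2F}\cot\psi_1-e^{2F}\cot\psi_2}
\ee
is constant there. (The vanishing of its differential is an analytic identity, valid also when $\sin\psi_1=0$.) By symmetry $2e^{-2F}(a+l)$ has the same value on $y=-1$. Hence $\varpi_1\propto dT$ on both parts of the axis, where $T=x^0+k_0\phi$. We take $T$ as the new time coordinate and identify $\phi$ modulo $2\pi$ at fixed $T$.

On $x=1$ we have $P_1=-1$, $P_2=1$ and
\[
\varpi_2\propto d\phi-\frac{e^{2F}(\tan\psi_1+\cot\psi_2)}{4\sigma}\,dx^0 .
\]
The coefficient is again constant. Thus $\varpi_2\propto d\phi'$ there, where $\phi'=\phi-\Omega_HT$ and $\Omega_H$ is a constant. For $\chi=0$ one has $\Omega_H=0$.

\textit{The potentials on the shell.} Put $f=[X^2-\sigma^2-a^2(1-y^2)]/\Sigma$. Comparing (\ref{KN}) with (\ref{metric}) we find $b^\sharp=b$ and
\be\label{sharp}
F^\sharp=F+\tfrac12\ln f,\qquad
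\mathcal A^\sharp=\mathcal A+D+e^{-2F}a(1-y^2)(f^{-1}-1),\qquad D=2e^{-2F}(a-ly)-k_0 .
\ee
On the shell, (\ref{orders}) gives $f=1-2\ep^2M/R+\mathcal O(\ep^4)$ and $D=\mathcal O(\ep^4)$. Therefore
\be\label{sharporders}
U^\sharp=U-M/R+\mathcal O(\ep^2),\qquad A^\sharp=A+\mathcal O(\ep),
\ee
where $U$ and $A$ are the components of $u$.

It remains to check that $\mathcal A^\sharp\nabla\phi$ is analytic with values in $C^{2,s}$ at the axis. Terms of the form $r^2\times C^{2,s}$ are harmless. Consider the cap $z\ge R_0/4$ of the ball. There $1-y$ and $1-\cos\theta_i$ have this form, so only $D_+=2e^{-2F}(a-l)-k_0$ needs attention.

The calculation behind (\ref{k0}) shows that $dD_+$ would vanish if both $P_i$ were replaced by 1. Hence $dD_+=\sum_i(P_i-1)\lambda_i$ with $\lambda_i\in C^{1,s}$. It follows that
\[
\mathbf B=\nabla\times(D_+\nabla\phi)=-r^{-1}*dD_+\in C^{1,s}.
\]
In Cartesian coordinates $D_+\nabla\phi=w_+(-x_2,x_1,0)$, where
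\[
w_+=\int_0^1tB_z(tx_1,tx_2,z)\,dt\in C^{1,s}.
\]
Its first derivatives are given by
\[
\pa_z(D_+\nabla\phi)=-\mathbf e_z\times\mathbf B,\qquad
\pa_j(w_+x_k)=w_+\delta_{jk}+\frac{x_jx_k}{r^2}(B_z-2w_+),\quad j,k=1,2 .
\]
These are $C^{1,s}$, since $B_z-2w_+$ and its gradient vanish on the axis. The map from $\mathbf B$ to $D_+\nabla\phi$ is thus bounded and linear. The lower cap follows by reflection, and the asserted analyticity of $u^\sharp$ is proved.

\textit{Regularity of the horizon.} The argument is the classical one \cite{Carter}. We have shown that
\[
\varpi_1=g_1\,dT+(1-y^2)g_2\,d\phi',\qquad \varpi_2=g_3\,d\phi'+(x^2-1)g_4\,dT,
\]
with $g_k$ analytic in $(x,y)$, and $g_1g_3\neq0$ on the boundary. Also $E$ is analytic and positive there. The leading term at $x=1$ of the equation $R_{xy}=0$ says that $\kappa_H^2=\sigma^2g_1^2/(\Sigma E)$ is constant along $x=1$. Suppose that the constant in $E$ is chosen so that the axis has no conical singularity, that is, $g_3^2=\Sigma E$ on $y=\pm1$. Then (\ref{KN}) is analytic and nondegenerate in the coordinates
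\[
\sqrt{x^2-1}\,e^{\pm\kappa_HT},\qquad \sqrt{1-y^2}\,(\cos\phi',\sin\phi'),
\]
the last two being used near the poles. This gives a bifurcate Killing horizon with spherical sections.

For bounded $x$ the functions $\psi_i$ and $H_i$ tend to their initial values, while $F\to0$ and $\mathcal A/\sigma\to0$. So (\ref{KN}), in units of $\ep^2M$, tends to the Kerr metric with spin $\chi$.

For $x\ge2$ we have $\nabla a,\nabla l=\mathcal O(\ep^4)$, $l=\mathcal O(\ep^4X)$ and $\nabla y=\mathcal O(1/X)$. Since $D$ vanishes on the axis,
\be\label{Dbound}
|D|\le\mathrm{const}\;\ep^4W .
\ee
For large $x$ this gives $|\mathcal A^\sharp|\le\mathrm{const}\,(|\ep|^3+x^{-2})W$. Together with the Kerr limit, it shows that $\pa_\phi$ is spacelike off the axis throughout the ball.

\section{Exact solutions}

We now prove Theorem 1. Let $\mathrm{Ext}$ be a bounded linear operator that extends $C^{2,s}$ triples from the shell outwards, preserves the symmetries, and gives zero for $R\geq2R_0$. Radial reflection followed by a cutoff will do. For $u\in\mathsf X_0$ define, on $R\ge R_0/2$,
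\be\label{glue}
\hat u=u+u_M+\mathrm{Ext}\,(u^\sharp-u-u_M).
\ee
This is analytic in $(u,\ep)$, and the last term vanishes at $\ep=0$. On the shell $\hat u=u^\sharp$, which solves the vacuum equations. We continue it inwards by the black hole of Sec.~\ref{hole}.

\textit{The free surface.} The function $\rho(h)$ is not analytic at $h=0$. We therefore fix the surface by a change of coordinates, in the manner of Hanzawa \cite{Hanzawa}. Since $n>1+s$, the Newtonian potentials and $h_0$ are $C^{3,s}$ near $\overline{\mathcal N}$. Let $\lambda$ be a smooth even cutoff, equal to 1 near $\mathcal S$ and supported in a small neighbourhood of $\mathcal S$ on which $\nabla h_0\neq0$. For small even $\eta\in C^{2,s}(\overline{\mathcal N})$ put
\be\label{Xi}
\Xi=\mathrm{id}-\lambda\eta\frac{\nabla h_0}{|\nabla h_0|^2},\qquad \hat h=h_0+(1-\lambda)\eta .
\ee
We regard $\hat u$ and $\hat h$ as the physical fields composed with $\Xi$. Near $\mathcal S$ we have $\hat h=h_0$, and elsewhere $h_0$ is bounded away from zero. Hence $\rho(\hat h)$ and $p(\hat h)$ are analytic in $\eta$ with values in $C^s$. The pulled-back differential operators are analytic in $\Xi\in C^{2,s}$.

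\textit{The conformal factor.} The form $\Xi^*\vartheta\in C^s(\overline{\mathcal D})$ is an analytic function of $(u,\eta,\ep)$. It is not yet known to be closed. We define $d\hat q$ as its orthogonal projection in $L^2(\mathcal D)$ onto gradients. The constant is fixed by $\hat q(x_*)=-\int_{x_*}^\infty\vartheta$. Here $x_*\in\mathcal D$ is an equatorial point beyond $\overline{\mathcal N}$, and the integral runs outwards along the equator. It converges because $\vartheta=\mathcal O(R^{-7/4})$.

The function $\hat q$ solves a Poisson equation whose source is the divergence of a $C^s$ field. By interior Schauder estimates \cite{GT}, it is analytic in $(u,\eta,\ep)$ with values in $C^{1,s}(\overline{\mathcal N})$. Equations (\ref{field}) need $q$ only on that set.

\textit{The implicit function theorem.} For the unknowns $(u,\eta,C)\in\mathsf X_0\times C^{2,s}(\overline{\mathcal N})\times\mathbb R$ we impose three conditions:

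(a) Eqs.~(\ref{field}) pulled back by $\Xi$, with $\Omega$ given by the rotation law and with no matter outside $\mathcal N$;

(b) $\hat h=\mathfrak h(\Xi^r,\hat u,C,\ep)$ on $\overline{\mathcal N}$;

(c) $\eta(\xin)=0$.

The residual of (a) vanishes on the shell, so it extends by zero to an element of $\mathsf Y_0$. Its nonlinear terms fall off as $R^{-7/2}$. The three residuals therefore define an analytic map into $\mathsf Y_0\times C^{2,s}(\overline{\mathcal N})\times\mathbb R$.

At $\ep=0$ this map vanishes for $\eta=0$, $C=c_0$ and $u=(U[\rho(h_0)],\mathbf A_0,b_0)$. Here $\mathbf A_0$ and $b_0$ solve the linear equations (\ref{fA}) and (\ref{fb}) with Newtonian sources.

Denote variations by dots. In the linearization replace $\dot u$ by $\dot u-\dot\Xi\cdot\nabla\hat u_0$, where $\hat u_0$ is the Newtonian value of $\hat u$. This substitution is invertible, because $\hat u_0\in C^{3,s}$ on the support of $\dot\Xi$. By (\ref{Xi}) the corresponding variation of $h$ is $(1-\lambda)\dot\eta-\dot\Xi\cdot\nabla h_0=\dot\eta$. The linearized map becomes
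\[
\Big(\Delta\dot U-4\pi\rho'\dot\eta,\quad
\Delta\dot{\mathbf A}+16\pi r^2\Omega_0\rho'\dot\eta\,\nabla\phi,\quad
\Delta\dot b-16\pi p'\dot\eta,\quad
\dot\eta+\dot U-\dot C,\quad \dot\eta(\xin)\Big),
\]
with $\rho'$ and $p'$ evaluated at $h_0$. Eliminating $\dot u$ leaves
\[
(\dot\eta,\dot C)\mapsto\big(\dot\eta+U[\rho'\dot\eta]-\dot C,\ \dot\eta(\xin)\big).
\]
This is the identity plus a compact operator. It is injective by (\ref{nondeg}), hence invertible. The analytic implicit function theorem \cite{Deimling} gives a locally unique solution $(u,\eta,C)$, which is a convergent power series in $\ep$.

\textit{All Einstein equations hold.} Return to the original coordinates. The sources in (\ref{field}) are $C^{1,s}$, so $U,A,b\in C^{3,s}$ near $\overline{\mathcal D}$, and (\ref{consistency}) applies. Since $\pa\bar\pa W=\mathcal O(\ep^4)$ and $\nabla W=\nabla r+\mathcal O(\ep^4)$, the form $\mathcal E=d\hat q-\Xi^*\vartheta$ obeys
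\[
|d\mathcal E|\le\mathrm{const}\;\ep^4|\mathcal E|\quad\mbox{in }\mathcal D .
\]
It is orthogonal to all gradients on a disc, so $\mathcal E=*d\varphi$ with $\varphi\in H^1_0(\mathcal D)$. The Poincar\'e inequality gives
\[
\|\nabla\varphi\|_{L^2}^2=\Big|\int\varphi\,d\mathcal E\Big|\le\mathrm{const}\;\ep^4\|\nabla\varphi\|_{L^2}^2 .
\]
Thus $\mathcal E=0$ for small $\ep$.

In vacuum $\vartheta$ is closed by (\ref{consistency}); near the horizon one uses the equivalent form (\ref{Theta}). The equation for the conformal factor is therefore solvable on the whole half-plane, with $q\to0$ at infinity. Its solution agrees with the one used in $\mathcal D$, by the normalization at $x_*$. In the ball it agrees with (\ref{KN}) for a suitable constant in $E$.

Now $q\in C^{2,s}$ near the fluid. Then (\ref{fb}) gives $b\in C^{4,s}$, and (\ref{theta}) gives $q\in C^{3,s}$. The Bianchi identity supplies the last Einstein equation. In vacuum the fields are analytic by elliptic regularity.

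On the axis (\ref{theta}) reduces to $\pa_z(\ep^4q-\ln B)=0$. Both terms vanish at infinity, so $\ep^4q=\ln B$ on both parts of the axis. This is the absence of conical singularities that was assumed in Sec.~\ref{hole}. Asymptotic flatness follows from the falloff in $\mathsf X$. We have proved (i) and (ii).

\textit{Convergence.} The fields $\hat u$, $\hat h$ and $\Omega\circ\Xi$ are analytic in $\ep$, and so is the primitive of $\Xi^*\vartheta$. Section \ref{hole} gives the same on every region $R_1\le R\le R_0$.

It remains to show that the spacetime does not depend on the cutoff. The physical fields are bounded in $C^{3,s}$ near $\overline{\mathcal N}$ and tend to their Newtonian values in $C^2$, hence in $C^3$. For another cutoff $\lambda'$, consider the pointwise equation
\[
h\circ\Xi'=h_0+(1-\lambda')\eta',
\]
with $\Xi'$ built from $\lambda'$ and $\eta'$ as in (\ref{Xi}). The derivative of its residual with respect to $\eta'$ is $-1$ in the Newtonian limit. It therefore has a solution $\eta'$ that tends to zero in $C^{2,s}$. So the same spacetime gives a small solution of (a)--(c) for $\lambda'$, and local uniqueness proves (iii).

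Finally, the change $(\ep,\chi)\to(-\ep,-\chi)$ sends $(\tau,\psi_1,\psi_2)$ to $(-\tau,-\psi_1,\pi-\psi_2)$. It reverses the signs of $a$, $l$, $k_0$ and $\mathcal A^\sharp$, and leaves $u^\sharp$ unchanged. For a law even in $\ep$ it preserves (a)--(c). Uniqueness gives (iv), and Theorem 1 is proved.

\section{Post-Newtonian corrections to angular velocity}

Take the law (\ref{law}) with finite $\delta\neq-1$, and let
\[
\Omega_*=w\left[(1+\ep^2\Psi)r^2e^{2\ep^2(\beta-\nu)}\right]^{-1/(1-\delta)},\qquad
s_1=\frac{\ep^2\omega}{\Omega_*},\qquad s_2=\ep^2r^2e^{2\ep^2(\beta-\nu)}\Omega_*^2 .
\]
The reciprocal of the first equation (\ref{Bernoulli}) gives an exact equation for $Y=\Omega/\Omega_*$,
\be\label{exact}
Y^{1-\delta}=\frac{1}{1-s_1/Y}+(\kappa-1)s_2Y^2+s_1s_2Y .
\ee
It generates the corrections of all orders from the metric. With $S=s_1+(\kappa-1)s_2$,
\be\label{second}
(1-\delta)\ln Y=S+s_1^2+s_1s_2-\frac{S^2}{2}+\frac{S\,[2(\kappa-1)s_2-s_1]}{1-\delta}+\mathcal O(\ep^6).
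\ee

The first spin term can be found explicitly. By (\ref{sharporders}), $\ep$ enters the equations for $U$, $\eta$ and $C$ only at second order. Nondegeneracy implies that these quantities have no term linear in $\ep$. The linear term of $\mathbf A$ is then harmonic away from the origin, and it decays at infinity. By (\ref{sharp}) and (\ref{Dbound}) it differs from $2\chi M^2r^2R^{-3}\nabla\phi$ by a field bounded near the origin. By Liouville's theorem the two coincide.

Now choose $\kappa=(1-3\delta)/(1+\delta)$ and $\Psi=4c_0$, the values derived in \cite{MM}. As in that paper, the constant in $\Phi$ is fixed by $\Phi=-M/R+(1-\delta)r^2\Omega_0^2/[2(1+\delta)]$. Equations (\ref{second}) and (\ref{newton}) yield
\be\label{Omega}
\Omega=\Omega_0+\frac{1}{c^2(1-\delta)}\left(\frac{A_0}{r^2}-2r^2\Omega_0^3-4\Omega_0h_0\right)
+\frac{2\chi M^2}{c^3(1-\delta)R^3}+\mathcal O(c^{-4}).
\ee
The 1PN term is that of \cite{MM}, and it contains the anti-dragging found in \cite{JMMP}. The spin appears half an order later than in \cite{KM}, because we keep $\chi$ fixed rather than the angular momentum of the hole.

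{\bf In summary, for every rotation curve $\Omega_0=w/r^{2/(1-\delta)}$ with $w\neq0$, $-\infty\le\delta\le0$ and $\delta\neq-1$, the exact solutions assumed in \cite{MM} exist. They include single tori and tori around black holes, the latter with $w^2>M$ in the Keplerian case. Their post-Newtonian series converge, and (\ref{Omega}) gives the first terms.}

\section{Concluding remarks}

We have shown that the general-relativistic rotation laws are realized by exact spacetimes. The result covers all admissible laws and all subextremal limiting spins. Inside the torus the weak-field effects of \cite{JMMP,MM} are Taylor coefficients of an exact solution. The series contain no logarithms of $c$, even though the field at the horizon is strong for every $c$.

The theorem has limits. We have not estimated the radius of convergence, so the torus must be many gravitational radii away from the hole. Tori near the innermost stable orbit, such as the most compact models of \cite{Karkowski}, are not covered. Nondegeneracy has been proved for thin self-gravitating rings and for light thick tori. For heavy thick tori it remains a condition on the linear Newtonian equation (\ref{nondeg}). We have assumed equatorial symmetry and $n>1$, and we make no claim about stability.

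\end{document}
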